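# Classifying simple nuclear C\*-algebras using the universal coefficient theorem for a single II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elliott, Gong, Lin and Niu proved that a unital simple separable C\*-algebra $A$ with finite decomposition rank and the UCT satisfies $\mathrm{gTR}(A\otimes Q)\le1$ and is classifiable. We replace the UCT by a weak form of its special case with coefficients in the one algebra $R^\omega$. The structure theorem persists, and the classification holds with KK-theory in place of K-theory. In particular, Schafhauser's KK-classification conjecture holds whenever $A\otimes Q$ satisfies the UCT, and it holds in general if the $R^\omega$-UCT problem has a positive answer.

## 1. Introduction

Call a C\*-algebra *regular* if it is unital, simple, separable, nuclear and $\mathcal Z$-stable. Write $Q$ for the universal UHF algebra, $R$ for the hyperfinite II₁ factor, and $R^\omega$ for its tracial ultrapower.

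### Previous results

The main theorem of [EGLN] concerns non-elementary unital simple separable algebras $A$ with finite decomposition rank and the UCT. It shows that $A\otimes Q$ has generalized tracial rank at most one. By [GLN], these algebras are therefore classified by the Elliott invariant.

Together with [TWW], [CETWW] and the Kirchberg–Phillips theorem, this classifies all regular algebras with the UCT. Another proof is in [CGSTW]. By the recent solution of the Toms–Winter conjecture [EHSSTW, Th, OAI], $\mathcal Z$-stability can be replaced by strict comparison for non-elementary algebras. The UCT is the remaining hypothesis not known to be necessary.

The Kirchberg–Phillips theorem has a UCT-free form. Its proposed tracial analogue is [Sch, Conjecture D], also listed as [STW, Problem LVII]. For regular $A$ and $B$, a *compatible pair* $(\kappa,\gamma)$ consists of an invertible $\kappa\in KK(A,B)$ and an affine homeomorphism $\gamma:T(B)\to T(A)$ such that
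$$\kappa_*[1_A]=[1_B],\qquad \gamma(\tau)(x)=\tau(\kappa_*x)\quad(x\in K_0(A),\ \tau\in T(B)).$$

**Conjecture (Schafhauser).** If a compatible pair exists, then $A\cong B$.

Beyond the UCT case, Schafhauser [Sch] proved this when the pair is induced by an embedding $A\to B$, and when $A$ and $B$ are both strongly self-absorbing. The recent preprint [X] extends the first result to group actions. It also observes that the UCT can be dropped if one is given a compatibility identity in KK-theory, rather than only on $K_0$.

Without the UCT, the structure theorem is known when $K_0$ separates traces [Wi]. Lin [L2] has announced that traces on unital simple separable nuclear algebras are always quasidiagonal, and that finite regular algebras of real rank zero have tracial rank zero. We do not use [X] or [L2].

### New results

Since $K_0(R^\omega)=\mathbb R$ and $K_1(R^\omega)=0$, the UCT for the pair $(A,R^\omega)$ says that the maps
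$$\alpha_A^i:KK^i(A,R^\omega)\to\operatorname{Hom}(K_i(A),\mathbb R),\qquad i=0,1,$$
are bijective. Whether this holds for all separable nuclear $A$ is the $R^\omega$-UCT problem [STW, Problem III]. We need less.

**Definition.** A separable nuclear algebra $A$ satisfies **(H)** if there are subsets $\Lambda_i\subseteq K_i(A)$, $i=0,1$, for which the maps
$$KK^i(A,R^\omega)\to\mathbb R^{\Lambda_i},\qquad z\mapsto(z_*x)_{x\in\Lambda_i},$$
are bijective.

This condition is invariant under KK-equivalence. In Section 3 we verify it in each of the following cases:

- **(a)** Both $\alpha_A^i$ are injective with closed range, for pointwise convergence. This includes the case where they are bijective, and the case where they are injective and $K_*(A)$ has finite rank.
- **(b)** $A\otimes Q$ satisfies the UCT.
- **(c)** $A=A_1\otimes\mathcal D$, where $A_1$ satisfies (H) and $\mathcal D$ is any finite strongly self-absorbing algebra.

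**Theorem A.** *Let $A$ and $B$ be regular, and suppose that $A$ satisfies (H). For every compatible pair $(\kappa,\gamma)$ there is an isomorphism $A\to B$ that induces $\gamma$ and has the same class as $\kappa$ in $KL(A,B)$.*

**Theorem B.** *Let $A$ be finite and regular and satisfy (H). Suppose that all its traces are quasidiagonal, as is the case when $A$ has finite decomposition rank. Then $\mathrm{gTR}(A\otimes Q)\le1$.*

**Corollary C.** *If $\alpha_A^0$ is injective for every separable nuclear $A$, then Schafhauser's conjecture is true. Thus a positive answer to Problem III of [STW] gives a positive answer to Problem LVII.*

Under the UCT, every isomorphism of Elliott invariants lifts to a compatible pair. So Theorems A and B contain the main theorem of [EGLN] and the unital classification theorem. By (c), Theorem A also contains Schafhauser's result on strongly self-absorbing algebras.

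The main new ingredient is a transfer theorem. Here $B^\infty$ is the uniform tracial sequence algebra and $\mathbb N^\dagger=\mathbb N\cup\{\infty\}$.

**Theorem D.** *Let $D$ be separable and nuclear with $KK^*(D,R^\omega)=0$. For every finite regular $B$,*
$$KK^*(D,B^\infty)=0=KK^*(D,C(\mathbb N^\dagger,B^\infty)).$$

To glue null-homotopies over a trace simplex, one needs uniform bounds on their matrix sizes and moduli of continuity. The hypothesis provides no such bounds directly. We obtain them by Baire category arguments.

We do not prove (H) for all nuclear algebras, so the conjecture remains open in general. Since no nuclear algebra is known to fail the UCT, no example is known that separates (H) from the UCT.

## 2. Conventions and quoted results

Write $\Sigma$ for suspension. For separable nuclear $A$ and arbitrary $N$, the group $KK^i(A,N)$ is the inductive limit over separable subalgebras of $N$. It agrees with E-theory [CH], so every extension in the second variable gives a six-term exact sequence.

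The group $KL(A,B)$ is $KK(A,B)$ modulo the classes $(\mathrm{ev}_\infty)_*z$, where $z\in KK(A,C(\mathbb N^\dagger,B))$ and $(\mathrm{ev}_n)_*z=0$ for all finite $n$.

Let $A$ and $B$ be finite and regular. Put $B_\infty=\ell^\infty(B)/c_0(B)$. Let $B^\infty$ be the quotient of $\ell^\infty(B)$ by the sequences with $\sup_\tau\tau(b_n^*b_n)\to0$. The trace-kernel extension is
$$0\to J\xrightarrow{\,j\,}B_\infty\xrightarrow{\,q\,}B^\infty\to0 .$$
Let $\iota=\iota_B:B\to B_\infty$ be the constant embedding, and put $\beta=q\iota$. A *reparametrization* is an endomorphism $\rho:(b_n)\mapsto(b_{r(n)})$ of this extension, where $r(n)\to\infty$.

None of the following results uses the UCT.

**(F1)** [CGSTW, §6; CETW, Proposition 2.1]. The limit traces have dense convex hull in $T(B^\infty)$. The unitary groups of all $M_n(B^\infty)$ are connected, so $K_1(B^\infty)=0$. The trace pairing identifies $K_0(B^\infty)$ with $V:=\operatorname{Aff}T(B^\infty)$.

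**(F2)** [CCEGSTW, Theorem D]. Every continuous affine $\gamma:T(B)\to T(A)$ is induced by a unital homomorphism $\theta$ from $A$ to the uniform tracial completion of $B$. This completion consists of the classes of uniform $2$-norm Cauchy sequences in $B^\infty$. Hence $\rho\theta=\theta$ for every reparametrization $\rho$.

**(F3)** [CGSTW, Theorem 7.10]; see [Sch, Theorem 2.2 and the proof of Theorem 2.5]. Let $\theta:A\to B^\infty$ be a unital homomorphism. A *lift* of $\theta$ is a unital homomorphism $\varphi:A\to B_\infty$ with $q\varphi=\theta$.

1. A lift exists if some $y\in KK(A,B_\infty)$ satisfies $q_*y=[\theta]$ and $y_*[1]=[1]$.
2. Given a lift $\varphi_0$ and $\lambda\in KK(A,J)$ with $\lambda_*[1]=0$, there is a lift $\varphi$ such that the Cuntz pair $(\varphi,\varphi_0)$ has class $[\varphi,\varphi_0]=\lambda$.
3. Two lifts with $[\varphi,\varphi']=0$ are unitarily equivalent.

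**(F4)** [Ga, Theorem 4.3]. Suppose a unital homomorphism $\varphi:A\to B_\infty$ is unitarily equivalent to $\rho\varphi$ for every reparametrization $\rho$. Then it is unitarily equivalent to $\iota\psi$ for a unital homomorphism $\psi:A\to B$.

**(F5)** [Sch, Lemma 3.1]. Let $\psi:A\to B$ be a unital homomorphism that is invertible in $KL$ and on traces. Suppose some unital homomorphism $\psi':B\to A_\infty$ satisfies $T(\psi'\psi)=T(\iota_A)$. Then there is a unital homomorphism $\chi:B\to A$ with $\chi\psi\approx\mathrm{id}_A$, where $\approx$ denotes approximate unitary equivalence.

**(F6)** Complemented partitions of unity [CETWW]. Let $a_1,\dots,a_d\in B_+$ satisfy $\sup_\tau\min_i\tau(a_i)<\varepsilon$. Then the uniform tracial ultrapower $B^\omega$ contains projections $p_1,\dots,p_d$ that commute with $B$, sum to $1$, and satisfy $\tau(p_ia_i)\le\varepsilon\tau(p_i)$ for all limit traces $\tau$.

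**(F7)** [L1, Lemma 3.4], based on work of Robert and Winter, as used in the proof of [EGLN, Theorem 4.4]. Suppose $A\cong A\otimes Q$. There is a unital simple inductive limit $C$ of $Q$-stabilized Elliott–Thomsen algebras with trivial $K_1$ that has the same ordered $K_0$-group, unit class, traces and pairing as $A$. Let $\gamma:T(C)\to T(A)$ be the identification. Suppose there are asymptotically multiplicative unital completely positive maps $H_n:A\to C$ with
$$\sup_{\tau\in T(C)}|\tau(H_n(a))-\gamma(\tau)(a)|\to0\qquad(a\in A).$$
Then $\mathrm{gTR}(A)\le1$.

We also use the standard fact that every separable subset of $R^\omega$ commutes with a unital copy of $R$.

## 3. Verifying (H)

**(a)** A class $z\in KK^i(A,R^\omega)$ comes from a separable subalgebra $N$. Let $e$ be a projection of trace $t$ in a copy of $R$ commuting with $N$. The homomorphism $N\to R^\omega$, $n\mapsto ne$, multiplies the trace by $t$. Hence the range of $\alpha_A^i$ is a real subspace of the algebraic dual of $K_i(A)\otimes\mathbb R$.

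If this subspace is closed, it is the full dual of a quotient of $K_i(A)\otimes\mathbb R$. Choose $\Lambda_i\subseteq K_i(A)$ mapping bijectively to a basis of that quotient.

**(b), (c)** A finite strongly self-absorbing algebra $\mathcal D$ embeds unitally in $R$. By repeatedly adjoining commuting copies of $\mathcal D$, we can place any separable subalgebra of $R^\omega$ inside a separable $\mathcal D$-stable subalgebra $N$ [TW].

The two factor embeddings $\mathcal D\to\mathcal D\otimes\mathcal D$ have the same invertible KK-class [DW]. Thus $-\otimes\mathcal D$ is a localization of the KK-category, and restriction $KK^i(A\otimes\mathcal D,N)\to KK^i(A,N)$ is bijective. Passing to the limit gives
$$KK^i(A\otimes\mathcal D,R^\omega)\cong KK^i(A,R^\omega).$$
For (c), take the images in $K_i(A_1\otimes\mathcal D)$ of the sets $\Lambda_i$ for $A_1$. For (b), take $\mathcal D=Q$, which identifies $\alpha_A^i$ with $\alpha^i_{A\otimes Q}$. ∎

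## 4. The transfer theorem

### 4.1. A Milnor sequence

Fix a dense sequence $d=(d_1,d_2,\dots)$ in $\Sigma D$. Exhaust the noncommutative $*$-polynomials over $\mathbb Q(i)$ without constant term by finite sets $\mathcal P_1\subseteq\mathcal P_2\subseteq\cdots$. Arrange that $\mathcal P_\ell$ involves only the first $\ell$ variables and contains each of them. For a C\*-algebra $N$, put
$$X_\ell(N)=\{x\in(N\otimes\mathcal K)^\ell:\ \|P(x)\|<\|P(d)\|+1/\ell\ \text{ for all }P\in\mathcal P_\ell\}.$$
This is a bounded open set with base point $0$. Forgetting coordinates gives maps $X_{\ell+1}(N)\to X_\ell(N)$, which we suppress from the notation.

Put $G_\ell^k(N)=\pi_k(X_\ell(N))$. For $k\ge2$ there is an exact sequence
$$0\to{\varprojlim}^1\,G^{k+1}_\ell(N)\to KK^{k-1}(D,N)\to\varprojlim G_\ell^k(N)\to0.\tag{1}$$
Sequences of this kind are known; compare [Da, WY, Ca]. Here is a derivation of this version.

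Replace $X_\ell(N)$ by its preimage in $(N\otimes\mathcal K)^{\mathbb N}$, which has the same homotopy type. The homotopy limit of the resulting decreasing tower is the space of paths $x:[1,\infty)\to(N\otimes\mathcal K)^{\mathbb N}$ with $x(t)\in X_\ell(N)$ for $t\ge\ell$. A based $k$-sphere in this space is such a path with $\Sigma^kN$ in place of $N$.

Such a path satisfies $\limsup_t\|P(x(t))\|\le\|P(d)\|$ for every $P$. It therefore defines an asymptotic morphism $\Sigma D\to\Sigma^kN\otimes\mathcal K$. Conversely, evaluating an asymptotic morphism at $d$ gives such a path after speeding up the parameter. Different choices give homotopic paths, by further speeding up and linear interpolation. The same constructions apply to homotopies.

So $\pi_k$ of the homotopy limit is $[[\Sigma D,\Sigma^kN\otimes\mathcal K]]=KK^{k-1}(D,N)$. Now (1) is the Milnor sequence of a tower of spaces [BK, IX.3.1].

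### 4.2. Bounded cycles

Fix $k\ge3$, and let $N$ be unital. A *cycle* in $X_\ell(N)$ is a continuous map $[0,1]^k\to X_\ell(N)$ vanishing on the boundary. Homotopies are through cycles. Write $z*z'$ for concatenation and $\bar z$ for reversal in the first coordinate.

Call a cycle or homotopy $f$ in $X_\ell(N)$ *$n$-bounded* if its coordinates are $n$-Lipschitz functions with values in $M_n(N)$, and
$$\|P(f(t))\|\le\|P(d)\|+1/\ell-1/n\qquad\text{for all }t\text{ and all }P\in\mathcal P_\ell.$$
Call it *bounded* if it is $n$-bounded for some $n$. By compactness of cubes and openness of $X_\ell(N)$, every class has a bounded representative. For the same reason, homotopic bounded cycles are joined by a bounded homotopy.

We use the elementary homotopies
$$z*0\simeq z\simeq 0*z,\qquad (z*a)*(\bar a*z')\simeq z*z',\qquad ze+z'e'\simeq(ze)*(z'e').\tag{2}$$
In the last one, $e,e'\in N$ are orthogonal projections commuting with the entries of $z$ and $z'$, and the two summands are shrunk into opposite halves of the cube. All of these homotopies come from changes of parameter, so they increase bounds by at most a constant factor.

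**Scaling in $R^\omega$.** Let $z_h$ be $n$-bounded cycles, and let $e_h$ be pairwise orthogonal projections commuting with all of them. The strong sum $\sum_hz_he_h$ is again an $n$-bounded cycle. The same holds for homotopies.

Let $e$ be a projection of trace $1/m$ in a copy of $R$ commuting with $z$. By (2) and connectedness of the unitary group, $m[ze]=[z]$. If $m[z]=0$, choose the copy of $R$ to commute also with a null-homotopy of $z*\dots*z$. Then $[z]=m[ze]=0$. Thus $G_\ell^k(R^\omega)$ is a rational vector space, and
$$[ze]=\tau(e)[z]\tag{3}$$
for every projection $e$ of rational trace in a copy of $R$ commuting with $z$.

**Systems.** A *system* over $N$ is a countable family of inequalities $\|P(y,x)\|\le a$. Here $P$ is a square matrix of $*$-polynomials, $y$ is a family of given elements of $N$, and each unknown in $x$ ranges over a prescribed closed ball.

The existence of an $n$-bounded cycle or homotopy with prescribed boundary values is expressed by a system. Its unknowns are the matrix entries of the values at rational points of the cube.

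For a finite subsystem, put
$$\operatorname{err}(y,x)=\sum\operatorname{Tr}\big((P(y,x)^*P(y,x)-a^2)_+\big)\in N_+,$$
where $\operatorname{Tr}$ sums the diagonal entries. This element vanishes exactly on solutions. It is uniformly $2$-norm continuous on bounded sets. The usual diagonal argument for ultrapowers gives:

**(Sat)** A system over $R^\omega$ is solvable if $\inf_x\tau(\operatorname{err}(y,x))=0$ for every finite subsystem. In particular, solvability is preserved by bounded entrywise $2$-norm limits of the parameters $y$.

### 4.3. Uniform null-homotopies in $R^\omega$

In this subsection $X_\ell=X_\ell(R^\omega)$ and $G_\ell=G_\ell^k(R^\omega)$. The first lemma is in the spirit of the Palamodov–Retakh theory of ${\varprojlim}^1$ for locally convex spaces.

**Lemma 1.** *Suppose $\varprojlim G_\ell=0={\varprojlim}^1G_\ell$. Then for every $\ell$ there is $j\ge\ell$ such that $G_j\to G_\ell$ is zero.*

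*Proof.* Suppose this fails for $\ell$. Put $I=\{\ell,\ell+1,\dots\}$. For each $j\in I$ choose $g_j\in G_j$ with nonzero image in $G_\ell$. The hypothesis says that
$$\Delta:\prod_{i\in I}G_i\to\prod_{i\in I}G_i,\qquad(v_i)\mapsto(v_i-v_{i+1}),$$
is bijective.

*Step 1: uniformly bounded representatives of all multiples.* For $i\in I$ and $m\in\mathbb Z$, fix a bounded cycle $a_{i,m}$ representing $mg_i$. Let $c\in\mathbb Z^I$ and $\mu\in\mathbb N^I$. A *$\mu$-solution for $c$* consists, for each $i\in I$, of

- a $\mu_i$-bounded cycle $w_i$ in $X_i$, and
- a $\mu_i$-bounded homotopy in $X_i$ from $w_i$ to $w_{i+1}*a_{i,c_i}$.

Let $\Gamma$ be the set of pairs $(c,\mu)$ for which a $\mu$-solution for $c$ exists. Each finite part of the corresponding system involves only finitely many coordinates of $(c,\mu)$. So $\Gamma$ is closed in the product topology, by (Sat). It projects onto $\mathbb Z^I$ because $\Delta$ is surjective.

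By the Jankov–von Neumann theorem, there is a Baire measurable map $c\mapsto\mu(c)$ with $(c,\mu(c))\in\Gamma$. Its restriction to some comeagre set $\Omega$ is continuous [Ke, 18.1, 21.6, 8.38].

Let $\delta_j\in\mathbb Z^I$ be the $j$th unit vector. Intersecting countably many translates of $\Omega$, choose $c\in\Omega$ such that $c+m\delta_j\in\Omega$ for all $m\ge1$ and $j\in I$. As $j\to\infty$, we have $c+m\delta_j\to c$ uniformly in $m$. Hence for each $h\in I$ there is $j(h)>h$ with
$$\mu(c+m\delta_{j(h)})_i=\mu(c)_i\qquad(i\le h,\ m\ge1).$$

Take a $\mu(c+m\delta_{j(h)})$-solution $(w_i')$ for $c+m\delta_{j(h)}$ and a $\mu(c)$-solution $(w_i)$ for $c$. Put $w_i^{h,m}=w_i'*\bar w_i$. The map $\Delta$ sends $([w_i^{h,m}])_i$ to the sequence whose only nonzero entry is $mg_{j(h)}$, in position $j(h)$. Injectivity of $\Delta$ gives
$$[w_i^{h,m}]=m\,g_{j(h)}\quad\text{in }G_i\qquad(i\le h).\tag{4}$$

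For $i\le h$, both solutions use the same cycle $a_{i,c_i}$, which cancels by (2). So there are integers $n_i$, independent of $h$ and $m$, with the following property. For $i\le h$, the cycle $w_i^{h,m}$ is $n_i$-bounded and is joined to $w_{i+1}^{h,m}$ by an $n_i$-bounded homotopy in $X_i$.

*Step 2: a contradiction.* Choose a copy of $R$ commuting with these countably many cycles and homotopies. In it, choose pairwise orthogonal projections $p_h$ of trace $2^{-h}$, and projections $e_{h,m}\le p_h$ of trace $2^{-h}/m$. Put
$$u_i^{h,m}=w_i^{h,m}e_{h,m},\qquad u_i^{h,\infty}=0\qquad(i\le h).$$
By (3) and (4), $[u_i^{h,m}]=2^{-h}g_{j(h)}$ for every finite $m$.

For $\mathbf m=(m_h)\in(\mathbb N^\dagger)^I$, define the $n_i$-bounded cycle
$$s_i(\mathbf m)=\sum_{h\ge i}u_i^{h,m_h}.$$
Cutting down the homotopies of Step 1 and summing them over $h\ge i+1$ gives
$$[s_i(\mathbf m)]-[s_{i+1}(\mathbf m)]=[u_i^{i,m_i}]\quad\text{in }G_i .$$
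The right side does not depend on $\mathbf m\in\mathbb N^I$. By injectivity of $\Delta$, the cycle $s_\ell(\mathbf m)$ is therefore homotopic to $s_\ell(1,1,\dots)$ for every $\mathbf m\in\mathbb N^I$.

Let $F_n$ be the set of $\mathbf m\in(\mathbb N^\dagger)^I$ for which there is an $n$-bounded homotopy in $X_\ell$ from $s_\ell(\mathbf m)$ to $s_\ell(1,1,\dots)$. The entries of $s_\ell(\mathbf m)$ depend $2$-norm continuously on $\mathbf m$. So $F_n$ is closed, by (Sat).

The sets $F_n$ cover the dense $G_\delta$ subset $\mathbb N^I$ of the compact metrizable space $(\mathbb N^\dagger)^I$. Hence some $F_n$ has nonempty interior. This interior contains a point $\mathbf m\in\mathbb N^I$. For large $h$, it also contains the point $\mathbf m'$ obtained by changing $m_h$ to $\infty$. Then
$$0=[s_\ell(\mathbf m)]-[s_\ell(\mathbf m')]=2^{-h}g_{j(h)}\quad\text{in }G_\ell,$$
contrary to the choice of $g_{j(h)}$. ∎

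**Lemma 2.** *Suppose $G_j\to G_\ell$ is zero. For every $n$ there is $n'$ such that each $n$-bounded cycle in $X_j$ has an $n'$-bounded null-homotopy in $X_\ell$.*

*Proof.* Fix $n$. All null-homotopies below are in $X_\ell$.

Let $z$ be an $n$-bounded cycle, and let $p$ be a projection of trace $2^{-h}$ in a copy of $R$ commuting with $z$. Then $z$ is an orthogonal sum of $2^h$ unitary conjugates of $zp$. By (2), if $zp$ has an $h$-bounded null-homotopy, then $z$ has a $\Phi(h)$-bounded one, where $\Phi(h)$ does not depend on $z$ or $p$.

If the lemma fails, choose $n$-bounded cycles $z_h$ in $X_j$ such that $z_h$ has no $\Phi(h)$-bounded null-homotopy. Choose orthogonal projections $p_h$ of trace $2^{-h}$ in a copy of $R$ commuting with all of them. For $U\subseteq\mathbb N$, put $z_U=\sum_{h\in U}z_hp_h$. Each $z_U$ is a bounded cycle in $X_j$, so it has a bounded null-homotopy.

By (Sat), the set of $U\in\{0,1\}^{\mathbb N}$ for which $z_U$ has an $n_0$-bounded null-homotopy is closed. Baire's theorem gives $n_0$ and a finite set $U$ such that $z_U$ and $z_{U\cup\{h\}}$ have $n_0$-bounded null-homotopies for all large $h$. The chain
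$$z_hp_h\simeq(z_hp_h)*0\simeq(z_hp_h)*z_U\simeq z_{U\cup\{h\}}\simeq0$$
gives null-homotopies of $z_hp_h$ with a bound independent of $h$. For large $h$ these are $h$-bounded, contradicting the choice of $z_h$. ∎

### 4.4. Gluing over the traces

Take integers $n_1<n_2<\cdots$ and extreme traces $\tau_1,\tau_2,\dots$ of $B$. By Connes' theorem we may identify each $\pi_{\tau_h}(B)''$ with $R$. We obtain a homomorphism
$$\pi:B^\infty\to R^\omega,\qquad(b_n)_n\mapsto(\pi_{\tau_h}(b_{n_h}))_h .$$
Call these homomorphisms *fibre maps*. The next lemma follows the local-to-global method of [CETWW, CETW].

**Lemma 3.** *A system over $B^\infty$ is solvable if its image under every fibre map is solvable.*

*Proof.* Lift the parameters to bounded sequences $(y_n)$. Fix a finite subsystem and $\varepsilon>0$. All unknowns below lie in their prescribed balls.

For all large $n$ and every extreme trace $\tau$, there is a tuple $x$ in $B$ with
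$$\tau(\operatorname{err}(y_n,x))<\varepsilon.\tag{5}$$
Otherwise, a sequence of counterexamples $(n_h,\tau_h)$ defines a fibre map. Lifting a solution in $R^\omega$ and applying Kaplansky's density theorem then gives a contradiction.

Fix such an $n$. We extend (5) to an arbitrary trace $\tau$. Its central decomposition $\tau=\int\sigma\,d\nu(\sigma)$ is concentrated on the extreme traces. Let $(x^{(i)})$ be a dense sequence of tuples in $B$. Partition the extreme traces into Borel sets $E_i$ on which $\sigma(\operatorname{err}(y_n,x^{(i)}))<\varepsilon$. Let $e_i\in\pi_\tau(B)''$ be the corresponding central projections. Then $\sum_ie_i\pi_\tau(x^{(i)})$ satisfies (5), and Kaplansky's theorem gives a tuple in $B$ that does too.

By compactness of $T(B)$, there are finitely many tuples $x^{(1)},\dots,x^{(d)}$ with
$$\sup_\tau\min_i\tau(\operatorname{err}(y_n,x^{(i)}))<\varepsilon.$$
Take projections $p_i$ from (F6) and put $x=\sum_ip_ix^{(i)}$ in $B^\omega$. Then
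$$\operatorname{err}(y_n,x)=\sum_ip_i\operatorname{err}(y_n,x^{(i)})$$
has trace at most $\varepsilon$ for every limit trace. So some term $x_n$ of a representing sequence for $x$ satisfies $\sup_\tau\tau(\operatorname{err}(y_n,x_n))<2\varepsilon$.

Finally, let the subsystem increase and $\varepsilon$ decrease to $0$ sufficiently slowly as $n\to\infty$. The resulting sequence $(x_n)$ solves the whole system in $B^\infty$. ∎

**Proof of Theorem D.** By (1), the hypothesis of Lemma 1 holds for every $k\ge3$. Given $k$ and $\ell$, take $j$ from that lemma.

Represent an element of $G_j^k(B^\infty)$ by an $n$-bounded cycle $z$. Its image under any fibre map is $n$-bounded. By Lemma 2, this image has an $n'$-bounded null-homotopy in $X_\ell(R^\omega)$, with $n'$ independent of the fibre map. By Lemma 3, $z$ is null-homotopic in $X_\ell(B^\infty)$. Thus $G_j^k(B^\infty)\to G_\ell^k(B^\infty)$ is zero.

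The same holds for $C(\mathbb N^\dagger,B^\infty)$. Indeed, after a small perturbation, any cycle over this algebra lies over a subalgebra that is a finite direct sum of copies of $B^\infty$.

For both algebras, the outer terms of (1) therefore vanish for $k=3$ and $k=4$. ∎

**Corollary 4.** *Let $A$ satisfy (H), and let $N$ be $B^\infty$ or $C(\mathbb N^\dagger,B^\infty)$, with $B$ finite and regular. Then evaluation*
$$KK^i(A,N)\to K_0(N)^{\Lambda_i}$$
*is bijective for $i=0,1$.*

*Proof.* Put $A_0=\bigoplus_{\Lambda_0}\mathbb C\oplus\bigoplus_{\Lambda_1}C_0(\mathbb R)$. The countable sets $\Lambda_i$ define a class in $KK(A_0,A)=KK^1(\Sigma A_0,A)$. Represent it by an extension
$$0\to A\otimes\mathcal K\to D\to\Sigma A_0\to0.$$
Then $D$ is separable and nuclear.

Whenever $K_1(N)=0$, we have $KK^i(A_0,N)=K_0(N)^{\Lambda_i}$. Up to sign, the connecting maps of the extension are the evaluation maps. So both are bijective if and only if $KK^*(D,N)=0$. This holds for $N=R^\omega$ by (H). Apply Theorem D and (F1). ∎

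## 5. Proof of Theorem A

If there are no traces, apply the Kirchberg–Phillips theorem. So assume that $A$ and $B$ are finite.

Take $\theta:A\to B^\infty$ inducing $\gamma$, as in (F2). By compatibility and (F1), $\theta_*=\beta_*\kappa_*$ on $K_0(A)$. Corollary 4 gives
$$[\theta]=\beta_*\kappa\quad\text{in }KK(A,B^\infty).\tag{6}$$
By (F3), this already gives a lift $A\to B_\infty$. To obtain a map into $B$, we construct a witness to (6) that is invariant under reparametrization.

### Step 1: an invariant witness

Represent $(\kappa,-1_B)\in KK(A\oplus B,B)$ by an extension
$$0\to\Sigma B\otimes\mathcal K\to E\xrightarrow{(a,b)}A\oplus B\to0 .$$
By exactness, $\kappa\circ[a]=[b]$, and there is $\eta\in KK(A,E)$ with $a_*\eta=1_A$ and $b_*\eta=\kappa$.

Form the mapping torus
$$L=\{(e,f)\in E\oplus C([0,1],B^\infty):\ f(0)=\theta a(e),\ f(1)=\beta b(e)\}.$$
Reparametrizations fix $\theta$ and $\beta$, so they act on $L$ by $\rho(e,f)=(e,\rho f)$.

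The extension $0\to\Sigma B^\infty\to L\to E\to0$ has connecting maps induced by $\pm([\theta a]-[\beta b])$, which is zero by (6). Hence $\eta$ lifts to some $\xi\in KK(A,L)$, and there is an exact sequence
$$0\to V\to K_1(L)\to K_1(E)\to0.\tag{7}$$

We claim that each element of $K_1(E)$ has a lift in $K_1(L)$ fixed by all $\rho$. Represent the element by a unitary $u$ over the unitization of $E$, with scalar part $1$. Its images $\theta a(u)$ and $\beta b(u)$ may be viewed as unitaries over $B^\infty$. By (F1), they are joined by a piecewise smooth unitary path $f$.

Consider the de la Harpe–Skandalis determinant $\det(f)\in V$, given by
$$\det(f)(\tau)=\frac1{2\pi i}\int_0^1(\tau\otimes\operatorname{Tr})(f'(t)f(t)^*)\,dt .$$
On loops, this is the isomorphism $K_1(\Sigma B^\infty)\cong K_0(B^\infty)=V$. After enlarging the matrix size and multiplying $f$ by a loop, we may assume $\det(f)=0$. Then $\det(\rho f)=0$ as well. So the loop $(\rho f)f^*$ has zero class, and $[(u,f)]$ is fixed by $\rho$. This proves the claim.

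By the surjectivity in Corollary 4, we may change $\xi$ by an element of $KK(A,\Sigma B^\infty)$ so that $\xi_*x$ is an invariant lift of $\eta_*x$ for every $x\in\Lambda_1$.

For any $\rho$, the class $\rho_*\xi-\xi$ maps to zero in $KK(A,E)$. So it comes from some $y\in KK(A,\Sigma B^\infty)$. By (7) and the choice of $\xi$, we have $y_*x=0$ for all $x\in\Lambda_1$. The injectivity in Corollary 4 gives $y=0$. Thus
$$\rho_*\xi=\xi\qquad\text{for every reparametrization }\rho.\tag{8}$$

### Step 2: a distinguished lift

Put
$$Y=\{(x,f,y)\in B_\infty\oplus C([0,1],B^\infty)\oplus B_\infty:\ f(0)=q(x),\ f(1)=q(y)\}.$$
Projection to the last coordinate is split by $s(y)=(y,q(y),y)$. Its kernel contains $J$ as an ideal, via $\epsilon(x)=(x,0,0)$, and the quotient is a cone. Hence $\epsilon_*$ and $s_*$ give an isomorphism
$$KK(A,Y)\cong KK(A,J)\oplus KK(A,B_\infty),$$
which commutes with reparametrizations.

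A lift $\varphi$ of $\theta$ defines a homomorphism
$$\Phi_\varphi:L\to Y,\qquad(e,f)\mapsto(\varphi a(e),f,\iota b(e)).$$
Let $d(\varphi)\in KK(A,J)$ be the first component of $(\Phi_\varphi)_*\xi$. Then
$$j_*d(\varphi)=[\varphi]-\iota_*\kappa,\qquad d(\varphi)-d(\varphi')=[\varphi,\varphi'],\qquad d(\rho\varphi)=\rho_*d(\varphi).\tag{9}$$

For the first identity, subtract the maps induced by the first and last coordinate projections of $Y$.

For the second, $\Phi_\varphi-\Phi_{\varphi'}$ takes values in $\epsilon(J)$. On a separable subalgebra of $L$ carrying $\xi$, the resulting Cuntz pair is the pullback of $(\varphi,\varphi')$ along $L\to E\to A$. This map sends $\xi$ to $1_A$.

The third identity follows from $\rho\Phi_\varphi=\Phi_{\rho\varphi}\rho$ and (8).

By (6) and (F3)(1), a lift $\varphi_0$ exists. The map $K_0(J)\to K_0(B_\infty)$ is injective because $K_1(B^\infty)=0$. So the first identity in (9) gives $d(\varphi_0)_*[1]=0$. By (F3)(2), choose a lift $\varphi$ with $[\varphi,\varphi_0]=-d(\varphi_0)$. Then $d(\varphi)=0$, and (9) gives
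$$[\varphi]=\iota_*\kappa,\qquad[\rho\varphi,\varphi]=0\quad\text{for all }\rho .$$
By (F3)(3) and (F4), $\varphi$ is unitarily equivalent to $\iota\psi$ for a unital homomorphism $\psi:A\to B$. Since $\varphi$ lifts $\theta$, we have $T(\psi)=\gamma$.

### Step 3: the isomorphism

The class $x=[\psi]-\kappa$ satisfies $\iota_*x=0$. So its image under the constant embedding $B\to\ell^\infty(B)$ comes from some $y\in KK(A,c_0(B))$. In $KK(A,C(\mathbb N^\dagger,B))$, the constant class $x$ minus $y$ evaluates to $0$ at every finite $n$ and to $x$ at $\infty$. Thus $[\psi]=\kappa$ in $KL(A,B)$.

The algebra $B$ also satisfies (H). Applying Steps 1 and 2 to $(\kappa^{-1},\gamma^{-1})$ gives a unital homomorphism $B\to A$ inducing $\gamma^{-1}$. So (F5) applies to $\psi$ and gives $\chi:B\to A$ with $\chi\psi\approx\mathrm{id}_A$.

Now $\chi$ is invertible in $KL$ and on traces. Apply (F5) to $\chi$, using $\iota_B\psi$ as the auxiliary map. This gives $\psi''$ with $\psi''\chi\approx\mathrm{id}_B$. Then $\psi''\approx\psi''\chi\psi\approx\psi$, so $\psi\chi\approx\mathrm{id}_B$.

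By Elliott's intertwining argument, $\psi$ is approximately unitarily equivalent to an isomorphism. That isomorphism has the required $KL$-class and trace map. ∎

**Proof of Corollary C.** Given $A$, let $\Lambda_i$ be a maximal $\mathbb Z$-independent subset of $K_i(A)$. Form $D$ as in the proof of Corollary 4. Then $K_*(D)$ is torsion. Injectivity of $\alpha^0_D$ and $\alpha^0_{\Sigma D}$ gives $KK^*(D,R^\omega)=0$. Hence $A$ satisfies (H), and Theorem A applies. ∎

## 6. Proof of Theorem B

**Lemma 5.** *Let $A$ and $B$ be finite and regular, and let $\zeta\in KK^1(A,C(\mathbb N^\dagger,J))$. If $(\mathrm{ev}_n)_*\zeta=0$ for all finite $n$, then $(\mathrm{ev}_\infty)_*\zeta=0$.*

*Proof.* Every separable subalgebra of $J$ lies in a stable separable one [CGSTW, §6]. Choose a stable separable $I\subseteq J$ over which $\zeta$ is defined and its finite evaluations vanish. Put $o=(\mathrm{ev}_\infty)_*\zeta\in KK^1(A,I)$.

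Represent $\zeta$ by an extension, and add an inverse extension so that the sum splits. We obtain homomorphisms
$$\begin{pmatrix}\sigma_n&b_n\\ b_n'&\sigma_n^-\end{pmatrix}:A\to M_2(\mathcal M(I)),\qquad n\in\mathbb N^\dagger .$$
At each element of $A$, the diagonal entries are strictly continuous in $n$. The off-diagonal entries lie in $I$ and are norm continuous in $n$. Modulo $I$, the map $\sigma_\infty$ represents $o$, and $\sigma_n^-$ represents $0$ for finite $n$.

Consider the uniformly bounded $*$-linear maps
$$\begin{pmatrix}\sigma_\infty&b_\infty\\ b_\infty'&\sigma_n^-\end{pmatrix}.$$
They are asymptotically multiplicative as $n\to\infty$. The upper left defect is zero. The off-diagonal defects tend to zero by strict convergence. The lower right defect at $(x,x')$ is $b'_\infty(x)b_\infty(x')-b_n'(x)b_n(x')$, which tends to zero in norm.

Each of these maps lifts a Busby map of class $o$. After adding a fixed absorbing trivial extension, all these Busby maps are unitarily equivalent by multiplier unitaries. So a single extension $0\to I\to F\to A\to0$ of class $o$ has a bounded, asymptotically multiplicative sequence of $*$-linear sections.

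It follows that the pullback of $0\to I_\infty\to F_\infty\to A_\infty\to0$ along $\iota_A$ splits. By naturality, $o$ vanishes in $KK^1(A,I_\infty)$. Hence it vanishes in $KK^1(A,I')$ for some separable $I'$ with $I\subseteq I'\subseteq I_\infty$.

Finally, the inclusion $I\subseteq J$ extends to a homomorphism $I'\to J$ by reindexing. Take a countable dense $\mathbb Q(i)$-$*$-subalgebra of $I'$ whose intersection with $I$ is dense in $I$. Represent its elements by double sequences $(x_{n,k})$ in $B$, constant in $n$ for elements of $I$. Send such an element to $(x_{n(k),k})_k$. If $n(k)\to\infty$ slowly enough, this is a contractive $*$-homomorphism with values in $J$. Thus $o$ vanishes in $KK^1(A,J)$. ∎

**Proof of Theorem B.** Condition (H) and quasidiagonality of traces pass to $A\otimes Q$. So assume $A\cong A\otimes Q$. Let $B$ be the model algebra in (F7), which is finite, regular and $Q$-stable. Take $\theta:A\to B^\infty$ inducing $\gamma$. Since the pairings agree,
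$$\theta_*K_0(A)\subseteq\beta_*K_0(B).$$
We show that $\theta$ has a lift.

*Classes from quasidiagonal traces.* Let $\sigma\in T(A)$, and let $p$ be a projection over $B_\infty$. Lift $p$ to projections $p_k$ over $B$. Each nonzero corner determined by $p_k$ is $Q$-stable, so it contains a unital copy of $Q$. Composing these embeddings with quasidiagonal approximations to $\sigma$ gives a homomorphism $\lambda$ from $A$ into matrices over $B_\infty$. It satisfies $\lambda(1)=p$ and $\tau\lambda=\tau(p)\sigma$ for every limit trace $\tau$.

Taking differences, we obtain for each $w\in K_0(B_\infty)$ a class $y(\sigma,w)\in KK(A,B_\infty)$ with
$$y(\sigma,w)_*[1]=w,\qquad q_*y(\sigma,w)_*x=\sigma(x)\,q_*w\quad(x\in K_0(A)).\tag{10}$$

*Matching $\theta$ on finite sets.* The group $q_*K_0(B_\infty)$ contains the real span of $\beta_*K_0(B)$. Indeed, by $Q$-stability, a projection over $B$ has subprojections of any rational proportion, and these proportions may converge to any $t\in[0,1]$.

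Let $W\subseteq K_0(A)$ be finite. On the finite-dimensional subspace of $\operatorname{Aff}T(A)$ spanned by the image of $W$, every linear functional is a linear combination of evaluations at traces. So there are finitely many traces $\sigma_i$, and elements $v_i$ in the real span of $\theta_*W$, with
$$\theta_*x=\sum_i\sigma_i(x)v_i\qquad(x\in W).$$
Write $v_i=q_*w_i$. By (10), the class $\sum_iy(\sigma_i,w_i)$, followed by $q$, agrees with $\theta_*$ on $W$.

Exhausting $K_0(A)$ by finite sets gives classes $y_n\in KK(A,B_\infty)$ such that, for each $x\in K_0(A)$, we have $(q_*y_n)_*x=\theta_*x$ for all large $n$.

*The lifting obstruction.* The group $K_0(C(\mathbb N^\dagger,B^\infty))$ consists of the eventually constant sequences in $V$. So Corollary 4, applied to both coefficient algebras, gives $z\in KK(A,C(\mathbb N^\dagger,B^\infty))$ with
$$(\mathrm{ev}_n)_*z=q_*y_n,\qquad(\mathrm{ev}_\infty)_*z=[\theta].$$
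Its boundary in $KK^1(A,C(\mathbb N^\dagger,J))$ vanishes at every finite $n$. By Lemma 5, the boundary of $[\theta]$ is zero. Hence $[\theta]=q_*y$ for some $y\in KK(A,B_\infty)$.

Put $w=[1]-y_*[1]$, so that $q_*w=0$. For any $\sigma\in T(A)$, (10) and Corollary 4 give $q_*y(\sigma,w)=0$. The class $y+y(\sigma,w)$ therefore satisfies the hypotheses of (F3)(1). So $\theta$ has a lift $A\to B_\infty$.

By the Choi–Effros theorem, this lift is represented by asymptotically multiplicative unital completely positive maps $H_n:A\to B$. Since they also represent $\theta$,
$$\sup_{\tau\in T(B)}|\tau(H_n(a))-\gamma(\tau)(a)|\to0\qquad(a\in A).$$
Now (F7) gives $\mathrm{gTR}(A)\le1$. ∎

## References

- **[BK]** A. K. Bousfield, D. M. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304, 1972.
- **[Ca]** J. Carrión, *A Milnor exact sequence for E-theory*, arXiv:2608.06496.
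- **[CCEGSTW]** J. Carrión, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Tracially complete C\*-algebras*, arXiv:2310.20594.
- **[CETW]** J. Castillejos, S. Evington, A. Tikuisis, S. White, *Classifying maps into uniform tracial sequence algebras*, Münster J. Math. 14 (2021).
- **[CETWW]** J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. 224 (2021).
- **[CGSTW]** J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I*, arXiv:2307.06480.
- **[CH]** A. Connes, N. Higson, *Déformations, morphismes asymptotiques et K-théorie bivariante*, C. R. Acad. Sci. Paris 311 (1990).
- **[Da]** M. Dadarlat, *Shape theory and asymptotic morphisms for C\*-algebras*, Duke Math. J. 73 (1994).
- **[DW]** M. Dadarlat, W. Winter, *On the KK-theory of strongly self-absorbing C\*-algebras*, Math. Scand. 104 (2009).
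- **[EGLN]** G. A. Elliott, G. Gong, H. Lin, Z. Niu, *On the classification of simple amenable C\*-algebras with finite decomposition rank, II*, arXiv:1507.03437.
- **[EHSSTW]** S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
- **[Ga]** J. Gabe, *A new proof of Kirchberg's $\mathcal O_2$-stable classification*, J. reine angew. Math. 761 (2020).
- **[GLN]** G. Gong, H. Lin, Z. Niu, *A classification of finite simple amenable $\mathcal Z$-stable C\*-algebras, I and II*, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).
- **[Ke]** A. S. Kechris, *Classical descriptive set theory*, Springer, 1995.
- **[L1]** H. Lin, *Crossed products and minimal dynamical systems*, J. Topol. Anal. 10 (2018).
- **[L2]** H. Lin, *C\*-algebras of essentially tracially rank one*, arXiv:2610.14711.
- **[OAI]** OpenAI, *Cuntz comparison and Jiang–Su absorption*, preprint, 2026, github.com/openai/math.
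- **[Sch]** C. Schafhauser, *KK-rigidity of simple nuclear C\*-algebras*, arXiv:2408.02745.
- **[STW]** C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.
- **[Th]** H. Thiel, *Ranks of operators and pureness of C\*-algebras*, arXiv:2610.06761.
- **[TW]** A. Toms, W. Winter, *Strongly self-absorbing C\*-algebras*, Trans. Amer. Math. Soc. 359 (2007).
- **[TWW]** A. Tikuisis, S. White, W. Winter, *Quasidiagonality of nuclear C\*-algebras*, Ann. of Math. 185 (2017).
- **[Wi]** W. Winter, *On the classification of simple $\mathcal Z$-stable C\*-algebras with real rank zero and finite decomposition rank*, J. London Math. Soc. 74 (2006).
- **[WY]** R. Willett, G. Yu, *Controlled KK-theory and a Milnor exact sequence*.
- **[X]** *A classification theorem for amenable, strongly outer actions*, arXiv:2612.11494.
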